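\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prp}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{crl}[lem]{Corollary}
\newtheorem{defi}[lem]{Definition}
\newtheorem{nota}[lem]{Notation}
\newtheorem{rque}[lem]{Remark}
\newtheorem{exe}[lem]{Example}
\numberwithin{equation}{section}

\newcommand\G{\mathbb{G}}
\newcommand\F{\mathbb{F}}
\newcommand\E{\mathbb{E}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cN{\mathcal{N}}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}

\title[Quantum group factors as free products]{Quantum group factors as free products: cocycles, free flows and a Stallings theorem for $\mathrm{II}_1$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\G$ be a compact matrix quantum group of Kac type such that $L^\infty(\G)$ is a non-injective factor. We prove that $L^\infty(\G)\simeq L^\infty(\G)*L(\F_\infty)$ as soon as the dual of $\G$ has a non-inner $L^2$-cocycle with cubic decay. No algebraic splitting is assumed. The same proof gives an analogue of Stallings' theorem on ends: it characterizes free products among $\mathrm{II}_1$ factors by the existence of a derivation. We deduce that the factors of all i.c.c.\ hyperbolic groups of conformal dimension less than $2$ are free products. The same holds for finitely presented i.c.c.\ groups with positive first $L^2$-Betti number, under a spectral condition. Finally, for fixed $N\ge8$, all the free wreath products $\G\wr_*S_N^+$ with $\G$ non-trivial and coamenable have the same von Neumann algebra.
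\end{abstract}

\maketitle

\section*{Introduction}

The free quantum groups of Wang \cite{Wan95,Wan98} and the free wreath products of Bichon \cite{Bic04} are compact quantum groups in the sense of Woronowicz \cite{Wor87}. Since Banica's work \cite{Ban97}, their von Neumann algebras have been compared with free products. Lemeux and Tarrago gave a categorical reason for the comparison in \cite{LT16}: up to monoidal equivalence, the dual of $\G\wr_*S_N^+$ is a subgroup of a free product. They derived approximation properties from this, and raised the question of Cartan subalgebras. Factoriality and fullness for $N\ge8$ are due to Wahl \cite{Wah15}. Fima and Troupel \cite{FT24} later wrote these algebras as amalgamated free products and used this to study primeness and Cartan subalgebras.

The general problem behind these results is to recognize, from an intrinsic property of a quantum group, that its von Neumann algebra is a free product. Cohomology is the natural candidate. The first $L^2$-Betti number is a monoidal invariant, and it is positive for free wreath products, see \cite{KRVV17}. For a finitely generated group $\Gamma$, Stallings' theorem produces a splitting over a finite subgroup from a non-inner cocycle $\Gamma\to\mathbb{C}\Gamma$.

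On the operator algebraic side, cocycles and derivations have been used to rule out decompositions. Peterson proved primeness in \cite{Pet09}. Dabrowski and Ioana \cite{DI16} excluded Cartan subalgebras in the presence of what they call an algebraic derivation. Popa and Vaes \cite{PV14} excluded them for weakly amenable groups with positive first $L^2$-Betti number. These factors thus share many properties with free products, but the methods do not produce a free product decomposition.

Recently, the isomorphism of the free group factors was obtained in \cite{OAI26}. It can be read as an absorption property, $L(\F_2)\simeq L(\F_2)*L(\F_\infty)$. We show here that absorption is a consequence of cohomology, and that it occurs for algebras in which no freeness is visible. This answers the following questions positively.
\begin{itemize}
\item Is there a Stallings theorem for $\mathrm{II}_1$ factors? The factors with a non-inner algebraic derivation considered in \cite{DI16} turn out to be exactly the free products of two diffuse finitely generated algebras. (See Theorem \ref{main} and Corollary \ref{stallings}.)
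\item Can a cocycle with infinite support force a quantum group factor to split? (See Theorem \ref{quantum}.) The precise statement is the following.

\smallskip
\textit{Let $\G$ be a compact matrix quantum group of Kac type such that $L^\infty(\G)$ is a non-injective factor. If there is a non-inner cocycle $\Pol(\G)\to L^2(\G)$ with cubic decay, then}
$$L^\infty(\G)\simeq L^\infty(\G)*L(\F_\infty).$$
\item Can $L(\Gamma)$ be a free product when $\Gamma$ splits over no amenable subgroup? This happens for the fundamental group of every compact hyperbolic $3$-manifold with non-empty totally geodesic boundary. (See Corollary \ref{hyp}.)
\item For fixed $N\ge8$, do the quantum reflection groups $H_N^{s+}$, $2\le s\le\infty$, all have the same von Neumann algebra? (See Corollary \ref{wreath}.)
\end{itemize}
Our result stops short of all quantum groups with positive first $L^2$-Betti number, because we need the decay assumption. Corollary \ref{betti} derives it from a spectral condition.

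The outer scheme of the proof consists in moving generators by small automorphisms until an additional free generator is captured. It should be credited to the solution of the free group factor problem \cite{OAI26}. We do not use the theorem of \cite{OAI26}, which is recovered as the case $\G=\widehat{\F_2}$. The infinitesimal generator of our automorphisms comes from Shlyakhtenko's paper \cite{Shl09}, and we exponentiate it by an argument of Bratteli and Robinson \cite{BR76}. The main new step is to show that a small corner of a long random word behaves as one coordinate of a harmonic oscillator. The other coordinate is a corner of a free circular element, and a quarter of a period exchanges the two.

Section \ref{secprel} contains preliminaries, and Section \ref{secclass} illustrates the decay assumption for classical groups. In Section \ref{secflow} we pass from cocycles to derivations and then to flows. Section \ref{secword} is the probabilistic part of the argument. The absorption theorem is proved in Section \ref{secabs}, and its consequences are collected in Section \ref{secalg}.

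\section{Preliminaries}\label{secprel}

\subsection{Derivations}
Let $(M,\tau)$ be a $\mathrm{II}_1$ factor. All normalized traces are denoted $\tau$, and $\langle x,y\rangle=\tau(x^*y)$.

\begin{nota}
We put $\cB=M\bar\otimes M^{op}$, so that $(a\otimes b)(c\otimes d)=ac\otimes db$.
\begin{enumerate}
\item[$\bullet$] $(a\otimes b)\#z=azb$ for $z$ in an algebra containing $M$.
\item[$\bullet$] $(a\otimes b)^\dagger=b^*\otimes a^*$. This is an antilinear $*$-automorphism of $\cB$, and $(\zeta\#z)^*=\zeta^\dagger\#z^*$.
\item[$\bullet$] $[x,\zeta]=(x\otimes1-1\otimes x)\zeta$ for $x\in M$ and $\zeta\in L^2(\cB)$.
\item[$\bullet$] $\mathsf{E}_1=\id\otimes\tau$ and $\mathsf{E}_2=\tau\otimes\id$, viewed as maps $L^2(\cB)\to L^2(M)$.
\end{enumerate}
\end{nota}

A \emph{generating space} is a finite dimensional self-adjoint subspace $V\subset M$, containing $1$, such that $\cA=\bigcup_nV^n$ is weakly dense. We put $E_0=\mathbb{C}1$ and $E_n=V^n\ominus V^{n-1}$ in $L^2(M)$. Then $E_n^*=E_n$, and both $VE_n$ and $E_nV$ lie in $E_{n-1}+E_n+E_{n+1}$. We write $\Pi_m$ for the projection of $L^2(\cB)$ onto $\bigoplus_{i+j=m}E_i\otimes E_j$. Following \cite{DI16}, we call $V$ \emph{non-amenable} if there is no sequence of unit vectors $\zeta_k\in L^2(\cB)$ with $[x,\zeta_k]\to0$ for all $x\in V$.

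A \emph{derivation} is a linear map $\partial:\cA\to L^2(\cB)$ with $\partial(xy)=(x\otimes1)\partial y+(1\otimes y)\partial x$. It is \emph{real} if $\partial(x^*)=(\partial x)^\dagger$, and \emph{inner} if $\partial=[\,\cdot\,,\zeta]$ for some $\zeta\in L^2(\cB)$. We denote by $\partial^*$ its Hilbert space adjoint.

\begin{defi}
A derivation $\partial$ is called
\begin{enumerate}
\item \emph{algebraic} if $\partial(\cA)\subset\cA\otimes\cA$ and $\partial^*(1\otimes1)$ exists and lies in $\cA$;
\item \emph{tame} if there are constants $K,R\ge0$ such that, for all $m,n$ and $x\in E_n$,
$$\|\Pi_m\partial x\|_2\le \frac{Kn}{(1+|m-n|)^3}\|x\|_2,\qquad\text{and}\qquad\Pi_m\partial x=0\ \text{ if }m<n-R.$$
\end{enumerate}
\end{defi}

Let $\eta\in\cB$ be in the domain of $\partial^*$ and let $a,b\in\cA$. Expanding $\partial(a^*xb^*)$ by the Leibniz rule gives Voiculescu's formula \cite{Voi98}:
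\begin{equation}\label{voic}
\partial^*\big((a\otimes b)\eta\big)=a\,\partial^*(\eta)\,b-\mathsf{E}_2\big(\eta\,\partial(a^*)^*\big)\,b-a\,\mathsf{E}_1\big(\eta\,\partial(b^*)^*\big).
\end{equation}
In both cases of the definition, $\partial^*$ maps $\cA\otimes\cA$ into $\cA$. In the algebraic case this follows from (\ref{voic}). In the tame case it holds because $\langle\eta,\partial(E_n)\rangle=0$ for $n$ large. In particular $\partial$ is closable, and it extends to the Banach algebra $\cD\subset M$ obtained by completing $\cA$ for the norm $\|x\|+\|\partial x\|_2$. Formula (\ref{voic}) remains true for $a,b\in\cD$, and its right hand side is continuous in $a,b$.

If $\partial$ is algebraic or tame, then so is $x\mapsto(\partial x)\xi$ for every $\xi\in\cA\otimes\cA$. In the tame case, this is because right multiplication by $\xi$ is bounded and changes the index $m$ by a bounded amount.

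\subsection{Three results on $\mathrm{II}_1$ factors}
Fix a free ultrafilter $\omega$. Recall that $M$ is full if $M'\cap M^\omega=\mathbb{C}$.

\begin{thm}\label{known}
Let $M$ be a $\mathrm{II}_1$ factor with separable predual.
\begin{enumerate}
\item \emph{(\cite[Theorem 1.1]{DI16}, \cite{Pet09})} If $M$ has a non-amenable generating space and a real closable non-inner derivation on $\cA$, then $M$ is full.
\item \emph{(\cite{Con76})} If $M$ is full, then $\cB$ is full.
\item \emph{(\cite[Appendix A.1]{Pop94})} Let $Q\supset M$ be a tracial von Neumann algebra, $y\in L^2(Q)$ and $\epsilon>0$. There is a finite partition of $1$ by projections $p_i\in M$ such that $\|\sum_ip_iyp_i-E_{M'\cap Q}(y)\|_2<\epsilon$.
\end{enumerate}
\end{thm}

\subsection{Quantum groups}
Let $\G$ be a compact matrix quantum group of Kac type, with Haar trace $\tau$, counit $\varepsilon$ and antipode $\kappa$. We choose a generating unitary corepresentation $u$ which is self-conjugate and contains the trivial one. We take $M=L^\infty(\G)$ and $V=\mathrm{span}\{u_{ij}\}$. Then $\cA=\Pol(\G)$, and $E_n$ is spanned by the coefficients of the irreducible corepresentations which appear for the first time in $u^{\otimes n}$.

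\begin{defi}
A \emph{cocycle} is a linear map $c:\Pol(\G)\to L^2(\G)$ such that $c(xy)=xc(y)+c(x)\varepsilon(y)$. It is \emph{inner} if $c(x)=(x-\varepsilon(x))\zeta$ for some $\zeta\in L^2(\G)$. It has \emph{cubic decay} if, for all $x\in\Pol(\G)$,
$$\dist(c(x),V^r)=O(r^{-3})\qquad(r\to\infty).$$
\end{defi}

It is enough to check the decay for $x$ in a set of algebra generators.

Since $\G$ is of Kac type, the formula $\Theta(b)=b_{(1)}\otimes\kappa(b_{(2)})$ defines a trace preserving $*$-homomorphism $\Theta:M\to\cB$. By invariance of $\tau$, the map
\begin{equation}\label{iso}
L^2(\G)\otimes L^2(\G)\to L^2(\cB),\qquad b\otimes y\mapsto(1\otimes y)\Theta(b)
\end{equation}
is isometric. The antipode axiom gives
\begin{equation}\label{antip}
(1\otimes x_{(2)})\Theta(x_{(1)})=x\otimes1,\qquad (1\otimes\kappa(x_{(2)}))[x_{(1)},\zeta]=(\Theta(x)-\varepsilon(x))\zeta .
\end{equation}
By the second identity, a sequence of almost central unit vectors would make $\varepsilon$ continuous on $C_r(\G)$. Hence $V$ is non-amenable whenever $\G$ is not coamenable, and in particular whenever $L^\infty(\G)$ is not injective.

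\section{Cocycles on classical groups}\label{secclass}

Let $\G=\widehat\Gamma$ with $\Gamma$ finitely generated. A cocycle has the form $c(g)=\lambda(g)\varphi-\varphi$, where $\varphi$ is a function on $\Gamma$ with square summable gradient. It is inner if and only if $\varphi\in\ell^2(\Gamma)+\mathbb{C}1$. Non-inner cocycles with finitely supported values exist only when $\Gamma$ has more than one end. Cubic decay is far less restrictive, as the following construction shows. It is the one used by Bourdon and Pajot in \cite{BP03}.

\begin{prp}\label{confdim}
Let $\Gamma$ be a non-elementary hyperbolic group whose boundary has Ahlfors regular conformal dimension less than $2$. Then $\Gamma$ has a non-inner cocycle with cubic decay.
\end{prp}

\begin{proof}
By assumption, $\partial\Gamma$ carries an Ahlfors $Q$-regular metric $d$, with $Q<2$, which is quasisymmetric to a visual metric. Let $O(g)\subset\partial\Gamma$ be the shadow, seen from the identity, of a ball of large fixed radius centered at $g$. Let $r(g)$ be its diameter for $d$.

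Shadows of neighbouring elements intersect, and shadows of elements of a given length have uniformly bounded overlap. By quasisymmetry and uniform perfectness, $O(g)$ contains a $d$-ball of radius comparable to $r(g)$, and $r(g)\le Ke^{-\theta|g|}$ for some $K,\theta>0$. Ahlfors regularity then bounds $\sum_{|g|=n}r(g)^Q$ independently of $n$. Therefore $\sum_{|g|=n}r(g)^2$ decays exponentially.

Fix $z_0\in\partial\Gamma$, choose $z_g\in O(g)$ and put $\varphi(g^{-1})=d(z_0,z_g)$. For a generator $s$ we have $|\varphi(s^{-1}g^{-1})-\varphi(g^{-1})|\le r(g)+r(gs)$, so $\varphi$ defines a cocycle with exponential decay. It is not inner, because $\varphi$ has several limit values at infinity.
\end{proof}

\begin{exe}\label{carpet}
Let $\Gamma$ be the fundamental group of a compact hyperbolic $3$-manifold with non-empty totally geodesic boundary. Its limit set is Ahlfors regular of dimension less than $2$ by \cite{Sul84}, so the proposition applies. This limit set is a Sierpi\'nski carpet, so $\Gamma$ splits over no amenable subgroup.
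\end{exe}

\section{Derivations and flows}\label{secflow}

\subsection{The derivation of a cocycle}

\begin{prp}\label{cocder}
If $\G$ has a non-inner cocycle with cubic decay, then $\Pol(\G)$ has a real, tame and non-inner derivation.
\end{prp}

\begin{proof}
Put $\partial x=(1\otimes x_{(2)})\Theta(c(x_{(1)}))$. This is a derivation by (\ref{antip}), and $\Theta(c(x))=(1\otimes\kappa(x_{(2)}))\partial x_{(1)}$. If we had $\partial=[\,\cdot\,,\zeta]$, then (\ref{antip}) would give $\Theta(c(x))=(\Theta(x)-\varepsilon(x))\zeta$. Projecting $\zeta$ onto $\Theta(L^2(\G))$, we would find that $c$ is inner. So $\partial$ is not inner.

For $x\in E_n$, the vector $\partial x$ lies in the closed span of the spaces $E_i\otimes E_iE_n$. Since $E_iE_n\perp E_j$ for $j<n-i$, we get $\Pi_m\partial x=0$ for $m<n$.

We turn to the estimate for $m\ge n$. For a matrix $X$ with entries in $L^2(\G)$, let $|X|$ be the norm of the map $(\lambda_I)_I\mapsto(\sum_I\lambda_IX_{IL})_L$. For a matrix $\gamma$ of the size of $u$, define
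$$X_k(\gamma)_{IL}=u_{i_1l_1}\cdots u_{i_{k-1}l_{k-1}}\gamma_{i_kl_k}\,\delta_{i_{k+1}l_{k+1}}\cdots\delta_{i_nl_n},\qquad X(\gamma)=\sum_{k=1}^nX_k(\gamma).$$
Then $c(u^{\otimes n})=X(c(u))$. The transpose of $u^{\otimes(k-1)}$ is unitary, so $|X(\gamma)|\le n|\gamma|$.

Let $\alpha=t^*u^{\otimes n}t$ be an irreducible corepresentation with coefficients in $E_n$, where $t$ is an isometric intertwiner. For $x=\sum\lambda_{ij}\alpha_{ij}$, put
$$\partial_\gamma x=\sum_{i,j,l}\lambda_{ij}(1\otimes\alpha_{lj})\Theta\big((t^*X(\gamma)t)_{il}\big).$$
Choosing one $t$ for each class of $\alpha$ defines $\partial_\gamma$ on $E_n$. It is linear in $\gamma$, and $\partial_{c(u)}=\partial$. By (\ref{iso}) and the Schur orthogonality relations,
$$\|\partial_\gamma x\|_2\le n|\gamma|\,\|x\|_2\qquad(x\in E_n).$$
Since $t\alpha=u^{\otimes n}t$, the vector $\partial_\gamma x$ is a linear combination of the vectors
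$$\sum_L(1\otimes u^{\otimes n}_{LJ})\Theta(X_k(\gamma)_{IL})=\sum_l\big(u_{i_1j_1}\cdots u_{i_{k-1}j_{k-1}}\otimes u_{lj_k}u_{i_{k+1}j_{k+1}}\cdots u_{i_nj_n}\big)\Theta(\gamma_{i_kl}),$$
where we used (\ref{antip}). If the entries of $\gamma$ lie in $V^r$, these vectors lie in $V^{k-1+r}\otimes V^{n-k+1+r}$, and they are killed by $\Pi_m$ for $m>n+2r$. Now write $c(u)$ as the sum of a matrix with entries in $V^r$ and a matrix of norm $O(r^{-3})$, and take for $r$ the largest integer with $m>n+2r$. This gives the required bound for $m>n$. For $m=n$ we use $\gamma=c(u)$ directly.

Thus $\partial$ is tame, and so is $\partial^\dagger:x\mapsto\partial(x^*)^\dagger$. The derivations $\partial+\partial^\dagger$ and $i(\partial-\partial^\dagger)$ are real and tame, and one of them is not inner.
\end{proof}

\subsection{The flows of a derivation}
From here to the end of Section \ref{secabs}, $M$ is a $\mathrm{II}_1$ factor with a generating space $V$, and $\partial$ is a real derivation which is algebraic or tame.

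\begin{nota}
Let $S_1,S_2$ be standard semicircular elements, free from each other and from $M$. We put $C=(S_1+iS_2)/\sqrt2$ and $\cN=M*W^*(C)$. We denote by $\cA_1\subset\cN$ the algebraic free product of $\cA$ and $\mathbb{C}\langle S_1,S_2\rangle$.
\end{nota}

The operation $\#$ extends to $\zeta,\zeta'\in L^2(\cB)$, and
\begin{equation}\label{sharp}
\|\zeta\#C+\zeta'\#C^*\|_2^2=\|\zeta\|_2^2+\|\zeta'\|_2^2 .
\end{equation}
For $\xi\in\cA\otimes\cA$, let $\delta_\xi:\cA_1\to L^2(\cN)$ be the $*$-preserving derivation given by
\begin{equation}\label{delta}
\delta_\xi(x)=(\partial x)\xi\,\#\,C+(\partial x)\xi^\dagger\#\,C^*\quad(x\in\cA),\qquad\delta_\xi(C)=-\partial^*(\xi^*).
\end{equation}

\begin{thm}\label{flow}
The operator $\delta_\xi$ is essentially skew-adjoint on $L^2(\cN)$. The unitary group which it generates restricts to a group of trace preserving automorphisms of $\cN$.
\end{thm}

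\begin{proof}
Put $\xi_1=(\xi+\xi^\dagger)/\sqrt2$, $\xi_2=i(\xi-\xi^\dagger)/\sqrt2$ and $\partial_ix=(\partial x)\xi_i$. The derivations $\partial_i$ are real, so the elements $J_i=\partial_i^*(1\otimes1)\in\cA$ are self-adjoint. With $\delta=\delta_\xi$, we have $\delta x=\sum_i\partial_ix\#S_i$ and $\delta S_i=-J_i$.

\emph{Step 1: $\tau\circ\delta=0$.} Extend $\partial_i$ to $\cA_1$ by $\partial_iS_j=0$. Then $\tau(J_iP)=(\tau\otimes\tau)(\partial_iP)$ for all $P\in\cA_1$. Indeed, this is true on $\cA$, and both sides vanish on reduced words containing a letter from $\mathbb{C}\langle S_1,S_2\rangle$.

Let $P=x_0S_{i_1}x_1\cdots S_{i_k}x_k$. Let $P_l$ be the word obtained by deleting $S_{i_l}$ and reading the rest cyclically from $x_l$. The letter $S_{i_l}$ contributes $-(\tau\otimes\tau)(\partial_{i_l}P_l)$ to $\tau(\delta P)$. The letter $x_j$ contributes a term with one new semicircular letter. By Wick's formula, this new letter is paired with some $S_{i_l}$, and the pairing gives the product of the traces of the two arcs between them. This product is the term of $(\tau\otimes\tau)(\partial_{i_l}P_l)$ in which $x_j$ is differentiated. Hence all contributions cancel. By the Leibniz rule, $\delta$ is skew-symmetric.

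\emph{Step 2: essential skew-adjointness.} If $\partial$ is algebraic, then $\delta$ sends the finitely many generators of $\cA_1$ to polynomials in these generators. Thus $\|\delta^kP\|\le K_P^{k+1}k!$ for each $P\in\cA_1$, and Nelson's theorem on analytic vectors applies.

Assume now that $\partial$ is tame. Wick products identify $L^2(\cN)$ with the sum of the spaces $L^2(M)^{\otimes(k+1)}$, indexed by the words $i_1\cdots i_k$ in $\{1,2\}$. The operator $\delta$ changes the parity of $k$ and raises $k$ by at most one. Its raising part $T$ is the sum, over $i$ and $j$, of $\partial_i$ applied to the $j$-th tensor factor. By skew-symmetry, $\delta=T-T^*$ on $\cA_1$.

Give the summand $E_{n_0}\otimes\dots\otimes E_{n_k}$ the length $k+\sum_jn_j$, and let $H_n$ be the sum of the summands of length $n$. The spaces $H_n$ are finite dimensional and span $\cA_1$. We claim that, for $\phi\in H_n$ and $\psi\in H_m$,
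\begin{equation}\label{block}
|\langle\psi,\delta\phi\rangle|\le K'\sqrt{nm}\,(1+|m-n|)^{-3}\|\phi\|_2\|\psi\|_2 .
\end{equation}
It is enough to prove this for $T$. Let $\phi_\nu$ be the components of $\phi$ in the summands $\nu$ of $H_n$. Let $\psi_{\nu,j,i}$ be the component of $\psi$ in the space obtained from $\nu$ by inserting the letter $i$ and replacing $E_{n_j}$ by the range of $\Pi_{n_j+m-n-1}$. By tameness we may assume $m-n-1\ge-R$, and $|\langle\psi,T\phi\rangle|$ is at most a constant times
$$(1+|m-n|)^{-3}\sum_{\nu,j,i}n_j\|\phi_\nu\|_2\|\psi_{\nu,j,i}\|_2 .$$
Clearly $\sum n_j\|\phi_\nu\|_2^2\le2n\|\phi\|_2^2$. A summand $E_{m_0}\otimes\dots\otimes E_{m_{k+1}}$ of $H_m$ occurs at most once for each $j$, and then $n_j\le m_j+m_{j+1}+R$. Hence $\sum n_j\|\psi_{\nu,j,i}\|_2^2\le(2+R)m\|\psi\|_2^2$. The Cauchy--Schwarz inequality gives (\ref{block}).

Let $\chi_N$ act on $H_n$ by the scalar $\max(0,1-n/N)$. The $(m,n)$ block of the commutator $[\delta,\chi_N]$ vanishes unless $\min(m,n)\le N$. By (\ref{block}), with $r=|m-n|$, its norm is at most
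$$K'\sqrt{N(N+r)}\,(1+r)^{-3}\,r/N\le K'(1+r)^{-3/2}.$$
So these commutators are uniformly bounded, and they tend strongly to $0$ by dominated convergence. If $\psi\in L^2(\cN)$ is orthogonal to $(1\pm\delta)\cA_1$, then
$$0=\mathrm{Re}\,\langle\psi,(1\pm\delta)\chi_N^2\psi\rangle=\|\chi_N\psi\|_2^2\pm\mathrm{Re}\,\langle\psi,[\delta,\chi_N]\chi_N\psi\rangle\longrightarrow\|\psi\|_2^2 .$$
Thus $\psi=0$, and $\delta$ is essentially skew-adjoint.

\emph{Step 3: automorphisms.} Let $y=y^*\in\cA_1$. By Step 1, $\tau(f(y)\delta y)=0$ for polynomial $f$, hence for continuous $f$. Taking the negative part is continuous in $L^2$. Therefore $\tau(y_-\bar\delta y)=0$ for every self-adjoint $y$ in the domain of the closure $\bar\delta$.

Let $x\in L^2(\cN)$ be positive, $t\in\mathbb{R}$ and $y=(1-t\bar\delta)^{-1}x$. Then $y$ is self-adjoint and $0\le\tau(y_-x)=-\|y_-\|_2^2$, so $y\ge0$. The same argument applies to matrices. Hence $e^{t\bar\delta}=\lim_k(1-t\bar\delta/k)^{-k}$ is completely positive for every real $t$. It fixes $1$, so it restricts to a unital complete order isomorphism of $\cN$, that is, an automorphism. It preserves $\tau$ because it is unitary.
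\end{proof}

\section{The probability of long words}\label{secword}

We assume from now on that $V$ is non-amenable and that $\partial$ is not inner. A sequence in $L^2(\cB)$ is called \emph{uniformly square integrable} if, for every $\epsilon>0$, it stays within $\|\cdot\|_2$-distance $\epsilon$ of a norm bounded sequence. Such a sequence defines a vector of $L^2(\cB^\omega)$.

\begin{prp}\label{words}
There are norm bounded sequences $w_n\in\cA$ and $\eta_n\in\cA\otimes\cA$ such that
\begin{enumerate}
\item $\|w_n\|_2\to1$ and $\|\eta_n\|_2\to0$;
\item $\|\partial^*\eta_n-w_n\|_2\to0$;
\item the sequences $\Gamma_n=(\partial w_n)\eta_n^*$ and $\Gamma'_n=(\partial w_n)(\eta_n^\dagger)^*$ are uniformly square integrable.
\end{enumerate}
\end{prp}

\begin{proof}
It suffices to find $w_n\in\cD$ and $\eta_n\in\cD\otimes\cD$. Indeed, by (\ref{voic}), each term can then be approximated from $\cA$ so closely that all the quantities in the statement change by at most $1/n$.

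Choose self-adjoint contractions $h_1,\dots,h_d$ spanning $V$. Let $v$ be uniformly distributed on the list $1,e^{\pm ih_1},\dots,e^{\pm ih_d}$ of unitaries of $\cD$. For $h=h_j$, functional calculus gives an invertible $f\in\cB$ with
\begin{equation}\label{divided}
e^{ih}\otimes1-1\otimes e^{ih}=f\,(h\otimes1-1\otimes h),\qquad\partial e^{ih}=f\,\partial h .
\end{equation}
Put $\pi(g)=g\otimes g^*$ for $g$ unitary. The law of $v$ is symmetric and charges $1$. So (\ref{divided}) and the non-amenability of $V$ give
$$\rho:=\|\E\,\pi(v)\|<1 .$$
Let $(v_k)_{k\in\mathbb{Z}}$ be independent copies of $v$, defined on the product space $\Omega$. For a given $n$ we write $g_k=v_1\cdots v_k$, $g'_k=v_{k+1}\cdots v_n$ and $w=g_n$.

\emph{Step 1: two martingales.} The map $A_g=(1\otimes g^*)\partial g$ satisfies $A_{gg'}=A_g+\pi(g)A_{g'}$. We pass to its harmonic representative by putting
$$\zeta=(1-\E\pi(v))^{-1}\E A_v,\qquad A^0_g=A_g+\pi(g)\zeta-\zeta .$$
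Then $\E A^0_v=0$. The vectors $A^0_v$ are not all zero, since otherwise (\ref{divided}) would give $\partial=[\,\cdot\,,-\zeta]$. We can therefore choose $B_v\in\cA\otimes\cA$, one for each value of $v$, such that
$$\E B_v=0,\qquad\E\langle B_v,A^0_v\rangle=1 .$$

For any family $X=(X_v)$ with $\E X_v=0$, the sums $X_{[n]}=\sum_{k\le n}\pi(g_{k-1})X_{v_k}$ form a martingale. We have $A_w=A^0_{[n]}-\pi(w)\zeta+\zeta$. With $b_k=(1\otimes v_k)B_{v_k}$, we put
$$\eta=\frac1n(1\otimes w)B_{[n]}=\frac1n\sum_{k=1}^n(g_{k-1}\otimes g'_k)\,b_k .$$
Then $\|\eta\|\le\beta:=\max_v\|B_v\|$. Orthogonality of martingale increments gives
\begin{equation}\label{ortho}
\E\,B_{[n]}^*B_{[n]}\le n\beta^2,\qquad\E\|\eta\|_2^2\le\beta^2/n,\qquad\E\langle\eta,\partial w\rangle\to1 .
\end{equation}

\emph{Step 2: the divergence of $\eta$.} Apply (\ref{voic}) to each term of $\eta$, and expand $\partial(g_{k-1}^*)$ and $\partial(g_k'^*)$ by the Leibniz rule. With $m_{kl}=v_{k+1}\cdots v_{l-1}$, we obtain
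$$n\,\partial^*\eta=\sum_{1\le k\le l\le n}g_{k-1}Z_{kl}\,g'_l ,$$
where $Z_{kk}=\partial^*b_k$ and, for $k<l$,
$$Z_{kl}=-\mathsf{E}_2\big(b_l\,\partial(v_k^*)^*(m_{kl}\otimes1)\big)-\mathsf{E}_1\big(b_k\,\partial(v_l^*)^*(1\otimes m_{kl})\big).$$
For $y\in L^2(M)$ we have
$$\E|\tau(m_{kl}y)|^2=\big\langle1\otimes1,(\E\pi(v))^{l-k-1}(y\otimes y^*)\big\rangle\le\rho^{l-k-1}\|y\|_2^2 .$$
Condition on $v_k,v_l$, and write $\partial(v_k^*)^*=\sum_sy_s\otimes e_s$ with $(e_s)$ orthonormal. An elementary tensor $a\otimes b$ of $b_l$ contributes $\sum_s\tau(m_{kl}ay_s)e_sb$ to the first term of $Z_{kl}$. The mean square norm of this contribution is at most $\rho^{l-k-1}\|a\|^2\|b\|^2\|\partial(v_k^*)\|_2^2$. The second term is treated symmetrically. Hence $\E\|Z_{kl}\|_2^2$ decays exponentially in $l-k$.

Let $\sigma$ be the shift on $\Omega$, and let $U$ be the unitary $Y\mapsto v_1(Y\circ\sigma)v_1^*$ of $L^2(\Omega;L^2(M))$. With $Y_j=Z_{1,j+1}\,g_{j+1}^*$, we have $\sum_j\|Y_j\|<\infty$ and
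$$(\partial^*\eta)w^*=\sum_{j=0}^{n-1}\frac1n\sum_{k=1}^{n-j}U^{k-1}Y_j .$$
By the mean ergodic theorem, this converges to a $U$-invariant vector $Y$. Approximate $Y$ by functions of finitely many coordinates and apply $U^{\pm k}$ with $k$ large. This shows that $Y$ is measurable both with respect to $(v_k)_{k\ge1}$ and with respect to $(v_k)_{k\le0}$. So $Y$ is constant. It then commutes with all values of $v$, and is a scalar because $M$ is a factor. Since $\langle\partial^*\eta,w\rangle=\langle\eta,\partial w\rangle$, the last relation of (\ref{ortho}) shows that $Y=1$. Therefore
\begin{equation}\label{diver}
\E\|\partial^*\eta-w\|_2^2\to0 .
\end{equation}

\emph{Step 3: uniform integrability.} Let $X$ be a family in $L^2(\cB)$ with $\E X_v=0$. Then
$$X_{[n]}B_{[n]}^*=\sum_k\pi(g_{k-1})X_{v_k}B_{v_k}^*\pi(g_{k-1})^*+\sum_kX_{[k-1]}B_{v_k}^*\pi(g_{k-1})^*+\sum_k\pi(g_{k-1})X_{v_k}B_{[k-1]}^* .$$
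We bound the first sum by the triangle inequality. The other two are martingales, and for the last one we use the first relation of (\ref{ortho}). This gives
\begin{equation}\label{second}
\E\|X_{[n]}B_{[n]}^*\|_2^2\le9n^2\beta^2\,\E\|X_v\|_2^2 .
\end{equation}
If the $X_v$ are bounded, the Burkholder--Gundy inequality of \cite{PX97} shows that $X_{[n]}$ and $B_{[n]}$ have norm $O(\sqrt n)$ in $L^8(L^\infty(\Omega)\bar\otimes\cB)$. So $n^{-1}X_{[n]}B_{[n]}^*$ is bounded in $L^4$. Approximating $A^0$ by bounded families of mean zero and using (\ref{second}), we see that $n^{-1}A^0_{[n]}B_{[n]}^*$ is uniformly square integrable in $L^\infty(\Omega)\bar\otimes\cB$.

By (\ref{ortho}), $n^{-1}\zeta B_{[n]}^*\to0$ in $L^2$. Hence the sequence
$$\Gamma_n=(\partial w)\eta^*=n^{-1}(1\otimes w)A_wB_{[n]}^*(1\otimes w)^*$$
is uniformly square integrable in $L^\infty(\Omega)\bar\otimes\cB$. Since $\pi(g)^\dagger=\pi(g)$, the same argument with $B^\dagger$ in place of $B$ applies to $\Gamma'_n=(\partial w)(\eta^\dagger)^*$.

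\emph{Step 4: choice of an outcome.} Let $\cB_K$ be the ball of radius $K$ in $\cB$. Choose $K_j$ such that, for all $n$, the variable $d_{n,j}=\dist(\Gamma_n,\cB_{K_j})+\dist(\Gamma'_n,\cB_{K_j})$ has expectation at most $4^{-j}$. The event $\sum_{j\ge1}2^jd_{n,j}\le2$ has probability at least $1/2$. By (\ref{ortho}) and (\ref{diver}), we can choose for each $n$ an outcome in this event in such a way that $\|\eta\|_2$ and $\|\partial^*\eta-w\|_2$ tend to $0$. The resulting sequences satisfy (1), (2) and (3).
\end{proof}

\section{Absorption of the free group factor}\label{secabs}

Let $\Gamma,\Gamma'\in L^2(\cB^\omega)$ be the vectors defined by Proposition \ref{words}. We have
$$\tau(\Gamma)=\lim_n\langle\partial^*\eta_n,w_n\rangle=1 .$$
If $\Gamma$ were equal to $1$ and $\Gamma'$ to $0$, the flow of $\xi=\eta_n^*$ would rotate $w_n$ onto $C$. We show that this is almost true after cutting by small projections.

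\begin{nota}
For projections $p,q\in M$ we put
$$e(p,q)^2=\|(p\otimes q)(\Gamma-1)(p\otimes q)\|_2^2+\|(p\otimes q)\Gamma'(q\otimes p)\|_2^2 .$$
\end{nota}

\begin{lem}\label{paving}
For every $\epsilon>0$ there are finite partitions of unity $(p_i)$ and $(q_j)$ by projections of $M$ such that $\sum_{i,j}e(p_i,q_j)^2<\epsilon^2$.
\end{lem}

\begin{proof}
Let $\mathcal{E}_1$ and $\mathcal{E}_2$ be the conditional expectations of $\cB^\omega$ onto the relative commutants of $M\otimes1$ and $1\otimes M^{op}$. They commute. By Theorem \ref{known} (1) and (2), $\cB$ is full, so $\mathcal{E}_2\mathcal{E}_1(\Gamma)=\tau(\Gamma)=1$. By Theorem \ref{known} (3), there are partitions such that
$$\Big\|\sum_i(p_i\otimes1)\Gamma(p_i\otimes1)-\mathcal{E}_1\Gamma\Big\|_2<\frac\epsilon4,\qquad\Big\|\sum_j(1\otimes q_j)(\mathcal{E}_1\Gamma)(1\otimes q_j)-1\Big\|_2<\frac\epsilon4 .$$
The sum of the first terms of the $e(p_i,q_j)^2$ is then less than $\epsilon^2/4$. This remains true when $(p_i)$ is refined.

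The formulas $\lambda(x)\zeta=(x\otimes1)\zeta$ and $\lambda'(x)\zeta=\zeta(1\otimes x)$ define two commuting representations of $M$ on $L^2(\cB^\omega)$. The sum of the second terms is at most $\langle\Gamma',\sum_i\lambda(p_i)\lambda'(p_i)\Gamma'\rangle$. Choose a unital copy of $M_k(\mathbb{C})$ in each $p_iMp_i$, and split $p_i$ into the projections $p_{i,1},\dots,p_{i,k}$ of a Haar distributed orthonormal basis. The mean of $\sum_sp_{i,s}\otimes p_{i,s}$ in $M_k(\mathbb{C})\otimes M_k(\mathbb{C})$ is $(1+\Sigma)/(k+1)$, where $\Sigma$ is the flip. So for some refinement, the sum of the second terms is at most $2\|\Gamma'\|_2^2/(k+1)$. It remains to take $k$ large.
\end{proof}

\begin{lem}\label{corner}
Let $(p_i)$, $(q_j)$ be finite partitions of unity in $M$, and fix a pair $(i,j)$. For every finite set $F\subset M$ and every $\theta>0$, there are $\alpha\in\mathrm{Aut}(\cN)$ and $x\in M$ such that
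\begin{enumerate}
\item $\|\alpha(z)-z\|_2<\theta$ for $z\in F$, and for $z=p_{i'}Cq_{j'}$ with $(i',j')\ne(i,j)$;
\item $\|\alpha(x)-p_iCq_j\|_2<e(p_i,q_j)+\theta$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $F\subset\cA$. By Kaplansky's theorem, choose self-adjoint contractions $a_{i'},b_{j'}\in\cA$ close to $p_{i'},q_{j'}$ in $\|\cdot\|_2$. We call a quantity \emph{negligible} if its limit as $n\to\omega$ can be made arbitrarily small by this choice. Put $a=a_i$, $b=b_j$ and
$$\xi=\eta_n^*(a\otimes b),\qquad\delta=\delta_\xi,\qquad x=aw_nb,\qquad y=aCb .$$
Let $(\alpha_t)$ be the flow given by Theorem \ref{flow}, and put $\alpha=\alpha_{\pi/2}$.

The sequence $\eta_n$ is bounded and tends to $0$ in $\|\cdot\|_2$. Hence, for fixed $z\in\cA$, both $(\partial z)\xi$ and $(\partial z)\xi^\dagger$ tend to $0$ in $L^2$, and $\|\delta z\|_2\to0$. For the same reason, (\ref{voic}) and Proposition \ref{words} (2) give $\|\delta C+x\|_2\to0$. By the Leibniz rule,
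$$\|\delta(a_{i'}Cb_{j'})+a_{i'}a\,w_n\,b\,b_{j'}\|_2\to0 .$$
It follows that $\|\delta(a_{i'}Cb_{j'})\|_2$ is negligible for $(i',j')\ne(i,j)$, and that $\|\delta y+x\|_2$ is negligible. Since $\|\alpha(z)-z\|_2\le\frac\pi2\|\delta z\|_2$ for $z\in\cA_1$, the norms in (1) are negligible.

In $\delta x$, the terms containing $\partial a$ or $\partial b$ tend to $0$. Up to these terms,
$$\delta x=(a\otimes b)\Gamma_n(a\otimes b)\,\#\,C+(a\otimes b)\Gamma'_n(b\otimes a)\,\#\,C^* .$$
Because $\Gamma$ and $\Gamma'$ belong to $L^2(\cB^\omega)$, replacing $a,b$ by $p_i,q_j$ here causes a negligible error. By (\ref{sharp}), $\|\delta x-y\|_2$ differs from $e(p_i,q_j)$ by a negligible amount. Finally,
$$\frac{d}{dt}\,\alpha_t(x\sin t+y\cos t)=\alpha_t\big((\delta x-y)\sin t+(\delta y+x)\cos t\big).$$
Integrating over $[0,\pi/2]$ gives $\|\alpha(x)-y\|_2\le\|\delta x-y\|_2+\|\delta y+x\|_2$. So (1) and (2) hold for a suitable choice of the approximations and then of $n$.
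\end{proof}

\begin{prp}\label{capture}
For every finite set $F\subset M$ and every $\epsilon>0$, there are $\alpha\in\mathrm{Aut}(\cN)$ and $x\in M$ such that $\|\alpha(z)-z\|_2<\epsilon$ for $z\in F$, and $\|\alpha(x)-C\|_2<\epsilon$.
\end{prp}

\begin{proof}
Take the partitions given by Lemma \ref{paving} for $\epsilon/2$, and add their members to $F$. List the pairs $(p_i,q_j)$ as $(P_k,Q_k)$, $1\le k\le m$, and put $y_k=P_kCQ_k$. Fix $\theta>0$.

We apply Lemma \ref{corner} to these pairs one after another. At step $k$ we use the finite set $F\cup\{x_1,\dots,x_{k-1}\}$, and we obtain $\alpha_k$ and $x_k$. Replacing $x_k$ by $E_M(\alpha_k^{-1}(y_k))$ only improves (2), so we may assume $\|x_k\|\le\|C\|$. Put $\alpha=\alpha_1\circ\dots\circ\alpha_m$. It moves the elements of $F$ by at most $m\theta$.

The automorphisms $\alpha_l$ with $l>k$ almost fix $x_k$, and those with $l<k$ almost fix $y_k$. Therefore $\alpha(x_k)=y_k+r_k$ with $\|r_k\|_2\le e(P_k,Q_k)+m\theta$. For $x=\sum_kP_kx_kQ_k$ we obtain
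$$\alpha(x)=C+\sum_kP_kr_kQ_k+O(\theta)$$
in $L^2$, with a constant depending only on $m$. The vectors $P_kr_kQ_k$ are pairwise orthogonal. Hence $\|\alpha(x)-C\|_2\le\epsilon/2+O(\theta)$, and we take $\theta$ small.
\end{proof}

All the ingredients of the main theorem are now in place.

\begin{thm}\label{main}
Let $M$ be a $\mathrm{II}_1$ factor with a non-amenable generating space $V$. Assume that there is a real non-inner derivation on $\cA$ which is algebraic or tame. Then
$$M\simeq M*L(\F_\infty).$$
\end{thm}

\begin{proof}
Let $\widetilde M=M*L(\F_\infty)$ be generated by $M$ and by free circular elements $C_1,C_2,\dots$. We first prove the following claim: for $y\in\widetilde M$, a finite set $F\subset M$ and $\epsilon>0$, there is $\alpha\in\mathrm{Aut}(\widetilde M)$ which moves $F$ by less than $\epsilon$ and satisfies $\dist(y,\alpha(M))<\epsilon$.

After enlarging $F$, we may assume that $y$ is a $*$-polynomial in the elements of $F$ and $C_1,\dots,C_k$. Apply Proposition \ref{capture} to $C_1,\dots,C_k$ in turn, each time adding to $F$ the element $x_j$ just obtained. Extend each $\alpha_j$ by the identity on the other circular elements. Then $\alpha=\alpha_1\circ\dots\circ\alpha_k$ almost fixes $F$ and sends $x_j$ close to $C_j$. The conditional expectation onto $\alpha(M)$ is a contraction for the operator norm, and it almost fixes $F$ and $C_1,\dots,C_k$. Evaluating the polynomial at their images gives an element of $\alpha(M)$ close to $y$. This proves the claim.

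Let $(m_k)$ be a $\|\cdot\|_2$-dense sequence in $M$. Let $(y_k)$ be a dense sequence in $\widetilde M$ in which every term is repeated infinitely often. Put $\beta_0=\id$. Given $\beta_{k-1}$, the claim provides $\alpha$ and $z_k\in M$ such that
$$\|\alpha(z_k)-\beta_{k-1}^{-1}(y_k)\|_2<2^{-k},\qquad\|\alpha(z)-z\|_2<2^{-k}\ \text{ for }z\in\{m_j,z_j:j<k\}.$$
Put $\beta_k=\beta_{k-1}\circ\alpha$. The maps $\beta_k$ are isometric for both norms, and $\beta_k(m_j)$ is a Cauchy sequence in $L^2$ for every $j$. So $\beta_k|_M$ converges pointwise in $\|\cdot\|_2$ to a trace preserving $*$-homomorphism $\beta:M\to\widetilde M$. We have $\|\beta(z_k)-y_k\|_2\le2^{1-k}$. The von Neumann algebra $\beta(M)$ therefore contains every $y_k$, and $\beta$ is onto.
\end{proof}

\section{Operator algebraic consequences}\label{secalg}

We begin with the analogue of Stallings' theorem.

\begin{crl}\label{stallings}
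For a $\mathrm{II}_1$ factor $M$, the following are equivalent:
\begin{enumerate}
\item $M$ is the free product of two diffuse finitely generated von Neumann algebras.
\item $M$ has a non-amenable generating space with a real, algebraic, non-inner derivation.
\item $M$ is finitely generated and $M\simeq M*L(\F_\infty)$.
\end{enumerate}
\end{crl}

\begin{proof}
Theorem \ref{main} gives (2)$\Rightarrow$(3). If (3) holds, then $M\simeq M*L(\F_2)$, which gives (1).

Let $M=M_1*M_2$ as in (1). Choose generating spaces $V_i\subset M_i$, each containing a Haar unitary. These two unitaries generate a free group, which acts on $L^2(\cB)$ through $\pi$ by a multiple of its regular representation. So $V_1+V_2$ is non-amenable. Put $\partial x=i[x,1\otimes1]$ on $V_1$ and $\partial=0$ on $V_2$. This derivation is real, and $\partial^*(1\otimes1)=0$ by freeness. It is not inner, because it is non-zero and the diffuse algebra $M_2$ has no non-zero central vector in $L^2(\cB)$.
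\end{proof}

\begin{thm}\label{quantum}
Let $\G$ be a compact matrix quantum group of Kac type such that $L^\infty(\G)$ is a non-injective factor. If $\G$ has a non-inner cocycle with cubic decay, then
$$L^\infty(\G)\simeq L^\infty(\G)*L(\F_\infty).$$
In particular, $L^\infty(\G)$ contains $L(\F_\infty)$ and has no Cartan subalgebra.
\end{thm}

\begin{proof}
We saw in Section \ref{secprel} that $V$ is non-amenable. The isomorphism follows from Proposition \ref{cocder} and Theorem \ref{main}. A free product of two $\mathrm{II}_1$ factors has no Cartan subalgebra by \cite{Ioa15}.
\end{proof}

Proposition \ref{confdim} now gives the next statement, which covers Example \ref{carpet}.

\begin{crl}\label{hyp}
Let $\Gamma$ be a non-elementary i.c.c.\ hyperbolic group whose boundary has Ahlfors regular conformal dimension less than $2$. Then $L(\Gamma)\simeq L(\Gamma*\F_\infty)$.
\end{crl}

For closed surface groups, the stronger statement that $L(\Gamma)$ is a free group factor has, to our knowledge, been announced by Shlyakhtenko. We claim no novelty in that case.

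Suppose that the algebra $\Pol(\G)$ has a finite presentation, with generators $x_1,\dots,x_d$. Applying the cocycle identity to the relations gives a matrix $D$ over $\Pol(\G)$. The map $c\mapsto(c(x_j))_j$ identifies the cocycles with $\ker D\subset L^2(\G)^d$. The number $\beta_1^{(2)}(\widehat\G)$ is the von Neumann codimension of the closure of the inner cocycles in $\ker D$.

\begin{crl}\label{betti}
Let $\G$ be of Kac type, with $\Pol(\G)$ finitely presented and $L^\infty(\G)$ a non-injective factor. Assume that $\beta_1^{(2)}(\widehat\G)>0$, and that the spectral projection $1_{(0,t]}(D^*D)$ has trace $O(t^6)$ as $t\to0$. The latter holds in particular if $D$ has closed range. Then the conclusions of Theorem \ref{quantum} hold.
\end{crl}

\begin{proof}
Normalize $D$ so that $\|D\|\le1$, and let $P$ be the projection onto $\ker D$. The spectral assumption gives $\|(1-D^*D)^r-P\|_2=O(r^{-3})$. The entries of $(1-D^*D)^r$ lie in $V^{kr}$ for a fixed $k$, so the columns of $P$ are cocycles with cubic decay. These columns generate $\ker D$ as a right $L^\infty(\G)$-module. Since $\beta_1^{(2)}(\widehat\G)>0$, one of them is not inner.
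\end{proof}

We come back to the quantum groups studied in \cite{LT16}.

\begin{crl}\label{wreath}
Let $\G$ be a non-trivial compact matrix quantum group of Kac type, let $N\ge8$ and put $M=L^\infty(\G\wr_*S_N^+)$. Then $M\simeq M*L(\F_\infty)$. If moreover $\G$ is coamenable, then
$$L^\infty(\G\wr_*S_N^+)\simeq L^\infty(S_N^+)*L(\F_\infty).$$
In particular the factors $L^\infty(H_N^{s+})$, $2\le s\le\infty$, are pairwise isomorphic.
\end{crl}

\begin{proof}
The algebra $M$ is a full $\mathrm{II}_1$ factor by \cite{Wah15}. The Hopf algebra $\Pol(\G\wr_*S_N^+)$ is universally generated by a magic unitary $(v_{ij})$ and by copies $\nu_i(\Pol(\G))$, where $\nu_i$ commutes with the $i$-th row. Put
$$c(\nu_1(a))=(\nu_1(a)-\varepsilon(a))v_{11},\qquad c(v_{ij})=0,\qquad c\circ\nu_i=0\ \ (i\ge2).$$
The cocycle identity gives the same value $\delta_{1j}c(\nu_1(a))$ on $\nu_1(a)v_{1j}$ and on $v_{1j}\nu_1(a)$. So $c$ extends to a cocycle, whose values are polynomial. It is non-zero because $\G$ is non-trivial. If it were inner, the implementing vector would make the counit of $S_N^+$ normal on $L^\infty(S_N^+)$, which is absurd. Theorem \ref{quantum} gives the first assertion.

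Put $P=L^\infty(S_N^+)$, which is a factor by \cite{Bra13}, and $L=L^\infty(\G)$. Let $A_i=\mathrm{span}_j\{v_{ij}\}$. By \cite{FT24}, $M$ is obtained from $P$ by taking successively the tracial amalgamated free products with $A_i\otimes L$ over $A_i$, for $i=1,\dots,N$. Hence $M*L(\F_\infty)$ is obtained in the same way from $P*L(\F_\infty)$.

The algebra $A_i\otimes L$ is itself the free product over $A_i$ of the algebras $A_i+v_{ij}\otimes L$. So the construction consists of $N^2$ steps of the form
$$Q\longmapsto Q'=Q*_{A_i}(A_i+p\otimes L),\qquad p=v_{ij}.$$
At each step $pQ'p=pQp*L$, and $p$ has central support $1$. Suppose that $Q\simeq P*L(\F_\infty)$. Then $pQp\simeq P^{1/N}*L(\F_\infty)$ by \cite{DR00}. If $\G$ is coamenable, $L$ is hyperfinite, and $L(\F_\infty)*L\simeq L(\F_\infty)$ by \cite{Dyk93}. Thus $pQ'p\simeq pQp$, and $Q'\simeq Q$ by amplification. By induction, $M*L(\F_\infty)\simeq P*L(\F_\infty)$.
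\end{proof}

We close with two questions which are left open.

\begin{rque}
Cubic decay was needed only for the essential skew-adjointness in Theorem \ref{flow}. If the latter held for all cocycles, Corollary \ref{betti} would hold for every compact matrix quantum group of Kac type with $\beta_1^{(2)}(\widehat\G)>0$ whose von Neumann algebra is a non-injective factor. We do not know whether this is the case.
\end{rque}

\begin{rque}
We do not decide whether $L^\infty(S_N^+)*L(\F_\infty)$ is a free group factor. By Corollary \ref{wreath}, for given $N\ge8$ this single question governs all the free wreath products $\G\wr_*S_N^+$ with $\G$ a non-trivial coamenable compact matrix quantum group of Kac type.
\end{rque}

\end{document}
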